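\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[T1]{fontenc}
\usepackage[hmargin=0.8in,height=8.6in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[An Operator Limit for the Local Spectrum of Wigner Processes]
{An Operator Limit for the Local Spectrum of Matrix Fractional Brownian Motion
and of General Wigner Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A limit theorem is established, on the scale of the level spacing, for the
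eigenvalues and eigenvector overlaps of a Wigner matrix whose entries have an
arbitrary dependence in time. In the bulk and at the edge, the limit is a
universal family of self-adjoint operators, obtained by adding an infinite
Gaussian matrix to the sine or Airy points and renormalizing. For the matrix
fractional Brownian motion with any Hurst parameter, this gives fractional
versions of the extended sine process and of the Airy line ensemble. The proofs
rest on a resolvent martingale, an approximate integration by parts and loop
equations.
\end{abstract}
\maketitle

\section{Introduction and main results}

Looking for a random matrix model of the non-commutative fractional Brownian
motion of Nourdin and Taqqu \cite{NT}, Pardo, P\'erez and P\'erez-Abreu
\cite{PPP} proved a functional law of large numbers for the eigenvalues of the
matrix fractional Brownian motion of \cite{NPA}, with Hurst parameter $H>1/2$.
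Their theorem has been extended to general Gaussian entries \cite{JPP}, and the
global fluctuations \cite{DJP} and the collisions \cite{JN} of the eigenvalues
have been described; see the survey \cite{SYY}. These results concern either a
fixed dimension or the macroscopic scale.

When $H=1/2$ the motion of individual eigenvalues in large dimension is also
understood. Dyson's Brownian motion converges to the extended sine process in
the bulk and to the Airy line ensemble at the edge, see for instance
\cite{FNH,KT,Ts,CH,HZ,AL}. That theory uses determinantal formulas or the closed
Markov equation of the eigenvalues. Neither is available when $H\neq1/2$,
because already three values of the process form a matrix model in which every
matrix is coupled to every other.

A more general question comes from physics. Simons and Altshuler \cite{SA}
predicted that the local correlations of a spectrum that depends on a parameter
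are universal once the parameter is rescaled (see also \cite{BR}). For a single
Wigner matrix, universality is a theorem \cite{BEYY,EYY}. For a family of Wigner
matrices, one has to find the limit and to show that it forgets how the entries
depend on the parameter.

In this paper we answer both questions, for any number of times. We work with
traces of products, as in free probability, so that the limit also records the
relative position of the eigenvectors at different times.

Fix $\beta\in\{1,2\}$, and let $\mathcal H_n$ be the real vector space of
$n\times n$ real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrices,
with inner product $\Tr XX'$. Let $T$ be any set. A \emph{Wigner process} is,
for each $n$, a family $(W(t))_{t\in T}$ of random elements of $\mathcal H_n$
such that:
\begin{enumerate}
\item[(W1)] the processes $(W_{ij}(t))_{t\in T}$, $i\le j$, are independent and
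centered;
\item[(W2)] for a kernel $\rho_n$ with $\rho_n(t,t)=1$ and all
$X,X'\in\mathcal H_n$,
\[
\E\big[\Tr(W(s)X)\Tr(W(t)X')\big]=\frac{2}{\beta n}\,\rho_n(s,t)\Tr XX';
\]
\item[(W3)] $\PP(\sqrt n\,|W_{ij}(t)|>x)\le C\exp(-x^c)$, with $c,C>0$
independent of $n,i,j,t$.
\end{enumerate}
Condition (W2) says that the entries are normalized as in the Gaussian orthogonal
or unitary ensemble and share the correlation function $\rho_n$. Their laws may
depend on $n,i,j$, and nothing else is assumed about the dependence in time.

We magnify the spectrum around an energy $E$ by a factor $L$, where
\[
E\in(-2,2),\quad L=n\sqrt{1-E^2/4}\quad\text{(bulk)},\qquad\text{or}\qquad
E=2,\quad L=n^{2/3}\quad\text{(edge)},
\]
and we set
\[
A_n(t)=L\,(W(t)-E),\qquad \Lambda=L^2/n,\qquad d_n(s,t)=2\Lambda\,(1-\rho_n(s,t)).
\]
Our hypothesis is that, for all $s,t\in T$,
\begin{equation}\label{hyp}
d_n(s,t)\longrightarrow d(s,t)\in[0,\infty],\qquad
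\liminf_{n\to\infty}\rho_n(s,t)>-1 .
\end{equation}
The second condition only excludes $W(t)\approx-W(s)$. Since $\sqrt{d_n}$ is a
pseudometric, $d(s,t)<\infty$ is an equivalence relation on $T$.

The limit is built as follows, independently for each equivalence class. Choose
a base point $o$ in the class and put
\[
v(t)=d(o,t),\qquad \Gamma(s,t)=\tfrac12\big(d(o,s)+d(o,t)-d(s,t)\big).
\]
The kernel $\Gamma$ is positive semidefinite, being the limit of
$\Lambda(\rho_n(s,t)-\rho_n(o,s)\rho_n(o,t))$. Let $G(t)$ be a centered Gaussian
process of infinite matrices whose $K\times K$ corners $G_K(t)\in\mathcal H_K$
satisfy
\begin{equation}\label{G}
\E\big[\Tr(G_K(s)X)\Tr(G_K(t)X')\big]=\tfrac2\beta\,\Gamma(s,t)\Tr XX'.
\end{equation}
Let $\xi=(\xi_j)_{j\ge1}$ be independent of $G$. In the bulk it is the
$\mathrm{Sine}_\beta$ point process of intensity $1/\pi$, listed by increasing
modulus. At the edge it is the $\mathrm{Airy}_\beta$ point process, listed in
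decreasing order. Define
\begin{equation}\label{AK}
A^K(t)=\diag(\xi_1,\dots,\xi_K)+G_K(t)-\kappa_K\,v(t)+\chi\,v(t)^2,
\end{equation}
where
\[
\kappa_K=\chi=0\quad\text{(bulk)},\qquad\qquad
\kappa_K=(12K/\pi^2)^{1/3},\quad\chi=1/4\quad\text{(edge)}.
\]
If $v(t)>0$, no column of $G(t)$ is square summable, so \eqref{AK} has no
direct meaning for $K=\infty$.

\begin{theorem}\label{main}
Let $W$ be a Wigner process satisfying \eqref{hyp}, in the bulk or at the edge.
\begin{enumerate}
\item[(i)] For each $t$, almost surely, the matrices $(A^K(t)-\ii)^{-1}$,
extended by zero, converge in Hilbert--Schmidt norm to the resolvent of a
densely defined self-adjoint operator $A(t)$ on $\ell^2(\mathbb N)$.
\item[(ii)] Jointly in law over any finite collection of choices of $p\ge1$,
$t_1,\dots,t_p\in T$ and $f_1,\dots,f_p\in C_c(\R)$,
\[
\Tr\big[f_1(A_n(t_1))\cdots f_p(A_n(t_p))\big]\longrightarrow
\begin{cases}
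\Tr\big[f_1(A(t_1))\cdots f_p(A(t_p))\big]&\text{if all $t_j$ are equivalent,}\\
0&\text{otherwise.}
\end{cases}
\]
\end{enumerate}
\end{theorem}

Taking $p=1$ gives the joint convergence of the local spectra, and $p=2$ gives
that of the squared overlaps of eigenvectors. Two local spectra coincide in the
limit if $d=0$ and are independent if $d=\infty$, however slowly $d_n$ diverges.
For finite $T$, the first condition in \eqref{hyp} always holds along a
subsequence. Hence every Wigner process that satisfies the second condition has
asymptotically the same local statistics as the Gaussian process with the same
covariance.

We now return to the model of \cite{PPP}. Let $H\in(0,1)$, and let $B^{(n)}$ be
the continuous centered Gaussian process in $\mathcal H_n$ whose covariance is
given by the formula in (W2) with the kernel
$\frac12(s^{2H}+t^{2H}-|t-s|^{2H})$. Denote its eigenvalues by
$\lambda^{(n)}_1(t)\ge\dots\ge\lambda^{(n)}_n(t)$. For $u\in\R$ put
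\[
t_u=\exp\big(u\Lambda^{-1/(2H)}\big),\qquad
\mathcal A^{(n)}_j(u)=L\big(t_u^{-H}\lambda^{(n)}_j(t_u)-E\big),\qquad
\Xi^{(n)}_u=\sum_{j=1}^n\delta_{\mathcal A_j^{(n)}(u)} .
\]
The time scale is thus $n^{-1/(2H)}$ in the bulk and $n^{-1/(6H)}$ at the edge.
Let $\mathcal M(\R)$ be the space of locally finite measures with the vague
topology.

\begin{theorem}\label{fbm}
For every $H\in(0,1)$, the processes $\Xi^{(n)}$ converge weakly in
$C(\R,\mathcal M(\R))$ to a stationary mixing process $\Xi^H$. It is a version of
the spectrum of the operators $A(u)$ obtained from \eqref{AK} when
$v(u)=|u|^{2H}$ and $G$ is an infinite two-sided matrix fractional Brownian
motion. At the edge, the curves $\mathcal A^{(n)}_j$ also converge jointly in
law, uniformly on compact sets, to the ordered atoms $\mathcal A^H_j$ of $\Xi^H$.

Let $\xi_j(u)$ be the atom of $\Xi^H_u$ nearest to $\xi_j$. Conditionally on
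$\Xi^H_0$, the processes $\eps^{-H}(\xi_j(\eps u)-\xi_j)$ converge as
$\eps\to0$, in finite-dimensional distributions, to independent fractional
Brownian motions of variance $\frac2\beta|u|^{2H}$. If $H\ne1/2$, then $\Xi^H$
is not a Markov process.
\end{theorem}

We call $\Xi^H$ the \emph{fractional sine process} in the bulk, and
$\mathcal A^H$ the \emph{fractional Airy line ensemble}. By Theorem \ref{main},
they are also the finite-dimensional limits for non-Gaussian entries with the
same covariance, such as Rosenblatt processes. We prove tightness on path space
only for Gaussian entries. For $H=1/2$ and $\beta=2$, the curves
$\mathcal A_j^{1/2}(2u)$ form the Airy line ensemble and $\chi v(2u)^2=u^2$.
The parabolic Airy line ensemble is therefore the spectrum of
$\lim_K\,[\diag(\xi_1,\dots,\xi_K)+G_K(2u)-2|u|\kappa_K]$, with $G$ a Hermitian
Brownian motion.

The closest earlier result is due to Sodin \cite{So}. He proved edge
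universality for the eigenvalues of time-dependent Wigner matrices and their
corners, for symmetric subgaussian entries and $d(s,t)$ proportional to $|s-t|$,
and described the limit through its moments. His moment method does not appear
to depend on that particular kernel, but it is a method for the edge. A
transition to independence at the edge was found for minors in \cite{BCEHK}.
Asymptotic independence in the bulk was proved in \cite{CES} for well separated
deterministic deformations of one matrix, and the decorrelation of the top
eigenvector under resampling in \cite{BLZ}. Operator models for a single time
are given in \cite{RRV,VV}. To our knowledge, the operators $A(t)$, the bulk
limit at three or more times for general $d$, and universality for arbitrary
dependence in time are new. The independence of different classes, and with it
the mixing of $\Xi^H$, uses a theorem from the recent preprint \cite{BH} of
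Bourgade and Huang. Nothing else here depends on that theorem.

Section 2 constructs the operators by adding one row at a time. Section 3 proves
an approximate Gaussian integration by parts that is valid on the scale of the
level spacing. In Section 4 we use it to control the Stieltjes transform and the
overlaps, and to treat inequivalent times. In Section 5 we replace the increments
of the process by Gaussian ones and prove Theorem \ref{main}. Section 6 proves
tightness and Theorem \ref{fbm}. Background on random matrices can be found in
\cite{AGZ}.

\section{The renormalized sum of a diagonal matrix and an infinite Gaussian matrix}

We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert--Schmidt
norms, and $(e_j)$ for the standard basis of $\ell^2$. If $M$ is a self-adjoint
operator on a closed subspace of $\ell^2$, then $R_M(z)$ denotes $(M-z)^{-1}$
extended by zero. For non-real $z,w$ the resolvent identity gives
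\[
R_M(z)-R_{M'}(z)=\big(1+(z-w)R_M(z)\big)\big(R_M(w)-R_{M'}(w)\big)
\big(1+(z-w)R_{M'}(z)\big).
\]
So if $R_{M_k}(z)$ converges in $\|\cdot\|_2$ for one non-real $z$, it converges
for all of them. The limit $R$ satisfies the resolvent identity and
$R(z)^*=R(\bar z)$. It is therefore $R_M$ for a self-adjoint $M$ on
$(\ker R)^\perp$, and we write $M_k\to M$. For $c\in[\frac12,2]$ and real $a,a'$,
the same identities give
\begin{equation}\label{shift}
\|R_{cM'+a'}(\ii)-R_{M+a}(\ii)\|_2\le C\|R_{M'}(\ii y)-R_M(\ii y)\|_2
+C\big(|c-1|+|a-a'|\big)\|R_M(\ii y)\|_2,
\end{equation}
where $C$ depends only on $y$ and on a bound for $|a|,|a'|$.

Let $(x_j)$ be a deterministic real sequence, finite or infinite, with
$\sum_j(1+x_j^2)^{-1}<\infty$. Let $G$ be a single Gaussian matrix as in
\eqref{G}, with $\Gamma=v\in[0,v_0]$. For $y\ge1$ put
\begin{gather*}
b_j=\frac1{x_j-\ii y},\qquad \gamma_K=\gamma_K(y)=\sum_{j\le K}\re b_j,\qquad
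\theta_K=\sum_{j>K}|b_j|^2,\\
M_K=\diag(x_1,\dots,x_K)+G_K+v\gamma_K,\qquad R_K=R_{M_K}(\ii y),\qquad
\sigma_K=\Tr R_K-\gamma_K,
\end{gather*}
and $\Omega=\{\sup_K|\sigma_K|\le y\}$. Note that $\theta_0\to0$ as $y\to\infty$.
The term $v\gamma_K$ is chosen so that $R_K$ is nearly a martingale in $K$.
Adding one Gaussian row at a time is also the mechanism behind the bead process
\cite{NV}, and the sums $\sum x_j^{-1}$ and $\sum x_j^{-2}$ are known to govern
infinite Dyson Brownian motions \cite{KT,AL}.

\begin{lemma}\label{mart}
There is $C$, depending only on $v_0$, such that for $0<\delta\le1$ and $K\ge0$,
\begin{gather}
\PP\Big(\sup_{K'}|\sigma_{K'}|>\delta y\Big)
\le C\delta^{-1}\big(\theta_0^{1/2}+\theta_0\big),\label{m1}\\
\E\Big[1_\Omega\sup_{K'>K}\Big\|R_{K'}-R_K-\sum_{K<j\le K'}b_je_je_j^*\Big\|_2\Big]
\le C\sqrt v\,\big(\theta_K^{1/2}+y\theta_K\big).\label{m2}
\end{gather}
\end{lemma}

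\begin{proof}
Let $\tau$ be the first $K$ with $|\sigma_K|>y$; here $R_0=0$ and $\sigma_0=0$.
Write $\E_K$ for expectation given $G_K$, and work on $\{\tau>K\}$. There
$\|R_K\|_2^2=\im\sigma_K/y\le1$. Abbreviate $b=b_{K+1}$, $a=\re b$, $e=e_{K+1}$,
$g=(G_{j,K+1})_{j\le K}$ and $\tilde R=R_{M_K+va}(\ii y)$. Since $|a|\le1$ and
$\tilde R-R_K=-vaR_K\tilde R$, we have $\|\tilde R\|_2\le C$ and
$|\Tr\tilde R-\gamma_{K+1}|\le Cy$. The Schur complement formula reads
\[
R_{K+1}=\tilde R+qV,\qquad V=(e-\tilde Rg)(e^*-g^*\tilde R),\qquad
\frac1q=\frac1b+h,
\]
where
\[
h=G_{K+1,K+1}+v(\gamma_{K+1}-\Tr\tilde R)-(g^*\tilde Rg-v\Tr\tilde R).
\]
The vector $g$ is Gaussian and independent of $G_K$, with $\E gg^*=vI$. Therefore
\[
(\E_K|h|^4)^{1/4}\le C\sqrt v\,y,\qquad \E_K\|V-ee^*\|_1^2\le Cv,\qquad
\E_KV=ee^*+v\tilde R^2 .
\]
As $q$ is a diagonal entry of $R_{K+1}$, we have $|q|\le1/y$. Using $q-b=-bhq$
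twice gives $|q-b|\le|b|^2|h|(1+|h|/y)$, so that
$(\E_K|q-b|^2)^{1/2}\le C\sqrt v\,y|b|^2$. Now
\[
R_{K+1}-R_K=b\,ee^*+N_{K+1}+Z_{K+1},
\]
where
\[
N_{K+1}=b\,(V-\E_KV),\qquad
Z_{K+1}=(q-b)V+v(b-a)\tilde R^2-v^2a^2R_K\tilde R^2 .
\]
Because $b-a=\ii y|b|^2$, the bounds above give
\[
\E_KN_{K+1}=0,\qquad \E_K\|N_{K+1}\|_1^2\le Cv|b|^2,\qquad
\E_K\|Z_{K+1}\|_1\le C\sqrt v\,y|b|^2 .
\]
Apply Doob's inequality to the martingale $\sum_j1_{\{\tau\ge j\}}N_j$, which
takes values in the Hilbert space of Hilbert--Schmidt operators, and the triangle
inequality to $\sum_j1_{\{\tau\ge j\}}Z_j$. Since $\Omega=\{\tau=\infty\}$, this
proves \eqref{m2}. Taking traces, we get
$\sigma_{K+1}-\sigma_K=\ii y|b|^2+\Tr N_{K+1}+\Tr Z_{K+1}$. The same argument
then gives $\E\sup_K|\sigma_{K\wedge\tau}|\le C(\theta_0^{1/2}+y\theta_0)$, and
\eqref{m1} follows from Markov's inequality.
\end{proof}

\begin{proposition}\label{op}
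Suppose that $(x_j)$ is infinite and that $\gamma_K(1)+\kappa_K$ converges. Then
$\diag(x_1,\dots,x_K)+G_K-v\kappa_K$ converges almost surely to a self-adjoint
operator with dense domain in $\ell^2$.
\end{proposition}

\begin{proof}
For each $y$, the matrix equals $M_K-v(\gamma_K(y)+\kappa_K)$. The scalar term
converges, since the series for $\gamma_K(y)-\gamma_K(1)$ converges absolutely.
By \eqref{m2}, $R_K$ is almost surely Cauchy on $\Omega$. By \eqref{m1},
$\PP(\Omega)\to1$ as $y\to\infty$. With \eqref{shift}, this gives almost sure
convergence to a self-adjoint operator $M$ on the range of some orthogonal
projection $P$.

It remains to show that $P=I$. Fix $j\le K$. Let $R^\circ$ be the resolvent at
$\ii y$ of $M_K$ with the $j$th row and column removed, and let $g$ be the
off-diagonal part of that column. Then
\[
\frac1{(R_K)_{jj}}+\ii y=x_j+G_{jj}+v(\gamma_K-\Tr R^\circ)
-(g^*R^\circ g-v\Tr R^\circ).
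\]
The difference $R_K-R^\circ$ has rank one, so $|\Tr R_K-\Tr R^\circ|\le2/y$ and
$\|R^\circ\|_2^2\le|\sigma_K|/y+2/y^2$. Also $g$ is independent of $R^\circ$. By
\eqref{m1}, the right side divided by $y$ tends to $0$ in probability as
$y\to\infty$, uniformly in $K$. Hence $y|(R_K)_{jj}|\to1$ in the same sense. But
$\lim_KR_K$ is the resolvent of a real translate of $M$, so
$\lim_Ky|(R_K)_{jj}|\le\|Pe_j\|^2$. Thus $Pe_j=e_j$ almost surely.
\end{proof}

To apply this to $\xi$, define $\fs(\zeta)=\ii$ in the bulk and
$\fs(\zeta)=\sqrt\zeta$ at the edge, for $\im\zeta>0$. Put
$\fs(\bar\zeta)=\overline{\fs(\zeta)}$.

\begin{lemma}\label{xi}
Almost surely, $\sum_j(1+\xi_j^2)^{-1}<\infty$, the limit
\[
S(\zeta)=\lim_{K\to\infty}\Big(\sum_{j\le K}\frac1{\xi_j-\zeta}+\kappa_K\Big)
\]
exists for all non-real $\zeta$, and $S(\ii y)-\fs(\ii y)\to0$ as $y\to\infty$.
\end{lemma}

\begin{proof}
Let $N(x)$ be the number of points between $0$ and $x$, with the sign of $x$. Let
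$\bar N(x)=x/\pi$ in the bulk and $\bar N(x)=-\frac2{3\pi}\max(-x,0)^{3/2}$ at
the edge. Then
\[
\E\big(N(x)-\bar N(x)\big)^2\le C\log(2+|x|).
\]
For $\beta=2$, see \cite{Sos}. For $\beta=1$, recall from \cite{FR} that every
second point of the union of independent orthogonal ensembles of sizes $n$ and
$n+1$ forms a unitary ensemble. So the sum of two independent copies of $N(x)$
for $\beta=1$ is, up to a bounded error, twice $N(x)$ for $\beta=2$, and the bound
follows.

The Borel--Cantelli lemma at the integers and monotonicity now give
$N(x)-\bar N(x)=O((1+|x|)^{2/3})$ almost surely. This proves the first claim.
After an integration by parts, it also shows that
$\int_{-X}^X(x-\ii y)^{-1}d(N-\bar N)(x)$ converges as $X\to\infty$ to a limit
that is $O(y^{-1/3})$. Take $X=|\xi_K|$. In the bulk,
$\int_{-X}^X(x-\ii y)^{-1}d\bar N\to\ii$. At the edge,
$\kappa_K=\frac2\pi\sqrt X+o(1)$ and
\[
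\int_{-X}^X\frac{d\bar N(x)}{x-\ii y}+\frac2\pi\sqrt X
=\frac1\pi\int_0^X\frac{\ii y\,dx}{\sqrt x\,(x+\ii y)}\longrightarrow\sqrt{\ii y}.
\]
For other $\zeta$, the series for $S(\zeta)-S(\ii)$ converges absolutely.
\end{proof}

\section{Integration by parts for the resolvents of a Wigner process}

In this section we show that the Gaussian integration by parts formula holds
approximately for functions of the local spectra. Let $W_1,\dots,W_k$ be values
of a Wigner process, with correlations $\rho_{ab}$. Let $\mu$ be the semicircle
law on $[-2,2]$, and put $m(z)=\int(x-z)^{-1}\mu(dx)$ and $\psi=L/n$. Define
\[
A_a=L(W_a-E),\qquad R_a(\zeta)=(A_a-\zeta)^{-1},\qquad
U_a(\zeta)=\Tr R_a(\zeta)-\psi^{-1}m(E+\zeta/L).
\]
The parameter $\zeta$ ranges over a fixed compact subset of $\C\setminus\R$ and
over $\{\pm\ii y:1\le y\le L\}$. Thus $|x-\zeta|\ge c(1+|x|)$ for real $x$. A
\emph{word} is a product of a fixed number of such resolvents. The formula
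$2m(z)+z=\sqrt{z^2-4}$ gives
\begin{equation}\label{m}
\psi^{-1}\im m(E+\ii y/L)\ge c\quad(1\le y\le L),\qquad
\psi^{-1}\big(m(E+\zeta/L)+E/2\big)\longrightarrow\fs(\zeta),
\end{equation}
where the limit is locally uniform on $\C\setminus\R$.

We use the rigidity and delocalization estimates of Erd\H os, Yau and Yin
\cite[Theorems 2.1 and 2.2]{EYY}. For all $\eps,D>0$, with probability at least
$1-Cn^{-D}$, the eigenvalues $\lambda_j$ and unit eigenvectors $u_j$ of $W_a$
satisfy
\begin{equation}\label{rig}
\sup_x\big|\#\{j:\lambda_j\le x\}-n\mu(-\infty,x]\big|\le n^\eps,\qquad
\max_j\|u_j\|_\infty^2\le n^{\eps-1}.
\end{equation}
Here $C$ depends only on $\eps$, $D$ and the constants in (W3).

Let $(X_\nu)$ be the standard orthonormal basis of $\mathcal H_n$. Each $X_\nu$
is supported on one \emph{position} $\{i,j\}$. Let $\partial_{a,\nu}$ be the
derivative in $W_a$ along $X_\nu$. For a position $e$ and $u\in[0,1]$, let
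$W^{e,u}$ be the tuple obtained by multiplying the entries at $e$ of every $W_a$
by $u$. We say that a smooth function $F$ on $\mathcal H_n^k$ has \emph{size}
$\omega$ if, for all $p\ge0$, $q\ge1$ and $\eps>0$, each of its partial
derivatives of order $p$ satisfies
\[
\Big\|\sup_{0\le u\le1}|\partial^pF(W^{e,u})|\Big\|_{L^q}\le Cn^\eps\omega .
\]
This is required uniformly in $n$, in all indices and spectral parameters, and
over all tuples satisfying (W1)--(W3) with given constants. Sizes multiply under
products.

\begin{lemma}\label{size}
For every word $\Pi$, the entries of $L\Pi$ have size $1$. If $\Pi$ has length at
least two, its entries have size $1/n$. Let $\Phi$ be a smooth function, with
polynomially bounded derivatives, of finitely many $U_a(\zeta)$ and traces of
words of length at least two. Then $\Phi$ has size $1$ and
$\partial_{a,\nu}\Phi$ has size $\psi$.
\end{lemma}

\begin{proof}
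All these functions and their derivatives are bounded by powers of $n$. So we may
assume \eqref{rig} and $|(W_a)_{ij}|\le n^{\eps-1/2}$, with $\eps$ small. Let
$x_j$ be the eigenvalues of $A_a$. Integrating by parts against the counting
function gives
\begin{equation}\label{Urough}
|U_a(\zeta)|\le\pi n^\eps/|\im\zeta|,
\end{equation}
as well as $\sum_j(1+|x_j|)^{-1}\le Cn^{1+\eps}/L$ and
$\sum_j(1+x_j^2)^{-1}\le Cn^\eps$. By delocalization, each resolvent $R$ satisfies
\begin{equation}\label{ent}
\max_{i,j}|LR_{ij}|\le Cn^{2\eps},\qquad
\max_i\|Re_i\|^2=\max_i\|R^*e_i\|^2\le Cn^{2\eps-1}.
\end{equation}
The corresponding resolvent for $W^{e,u}$ is $R'=R-R\Delta\,LR'$, where $\Delta$
has at most two nonzero entries, of modulus at most $n^{\eps-1/2}$. Hence
\eqref{ent} holds for $R'$ too. The trace changes by $O(1)$, since $\Delta$ has
rank at most two. For words of length at least two, \eqref{ent} and the
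Cauchy--Schwarz inequality give $|\Pi_{ij}|\le Cn^{2\eps-1}$.

Next, $\partial_{a,\nu}R_a=-LR_aX_\nu R_a$. So a derivative of $\Pi_{ij}$ is a
bounded linear combination of terms $L\Pi'_{ii'}\Pi''_{j'j}$, where the lengths
of $\Pi'$ and $\Pi''$ add up to the length of $\Pi$ plus one. If $\Pi$ has length
at least two, so does one of $\Pi',\Pi''$. Since $L\le n$, the first two claims
follow by induction. Finally,
\begin{equation}\label{dtr}
\partial_{a,\nu}\Tr\Pi=-L\sum\Tr(X_\nu\Pi'),
\end{equation}
a finite sum over words $\Pi'$ of length at least two that begin and end with a
resolvent of $A_a$. This has size $\psi$, and the chain rule gives the last claim.
\end{proof}

Let $Y$ be a further random matrix such that $(Y,W_1,\dots,W_k)$ satisfies (W1)
and the covariance identity in (W2). We write $\langle Y,W_a\rangle$ and
$|Y|^2=\langle Y,Y\rangle$ for the numbers that take the place of $\rho_n$. The
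next lemma is a cumulant expansion in the manner of \cite{KKP}. Its third order
term is small because of a sign symmetry, an effect known in the form of unmatched
indices \cite{SX}. What matters for us is that the error is proportional to $|Y|$.

\begin{lemma}\label{ibp}
Let $F$ be a matrix-valued function of $W=(W_1,\dots,W_k)$ whose entries have
size $\omega$. Suppose that $F(DW_1D,\dots,DW_kD)=DF(W)D$ for every diagonal
matrix $D$ with entries $\pm1$. Then, for every $\eps>0$,
\[
\E\Tr(YF)=\frac2{\beta n}\sum_a\langle Y,W_a\rangle
\sum_\nu\E\Tr(X_\nu\,\partial_{a,\nu}F)+O(n^\eps\omega|Y|).
\]
\end{lemma}

\begin{proof}
Call a function \emph{$i$-odd} if it changes sign when all $W_a$ are conjugated
by $I-2e_ie_i^*$. We first show that an $i$-odd function $g$ of size $\omega$
satisfies
\begin{equation}\label{odd}
\E g(W)=O(n^{\eps-1/2}\omega).
\end{equation}
For $j\ne i$, one at a time, replace the vector $((W_a)_{ij})_a$ by an independent
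Gaussian vector with the same covariance. All intermediate tuples satisfy
(W1)--(W3). By Taylor's formula around the value zero of that vector, each
replacement changes $\E g$ by $O(n^{\eps-3/2}\omega)$. After $n-1$ replacements
the law is invariant under the conjugation, so the expectation vanishes. This
proves \eqref{odd}.

Now $\Tr(YF)=\sum_\nu\eta_\nu g_\nu$, with $\eta_\nu=\Tr(YX_\nu)$ and
$g_\nu=\Tr(X_\nu F)$. Fix $\nu$, with position $e$, and drop the index. Let
$(w_\alpha)$ be the real coordinates of $W_1,\dots,W_k$ at $e$. The vector
$(\eta,w)$ is centered and independent of $W^{e,0}$, and
$\|\eta\|_{L^2}\le C|Y|n^{-1/2}$. By Taylor's formula and H\"older's inequality,
\[
\E[\eta g(W)]=\sum_\alpha\E[\eta w_\alpha]\,\E\partial_\alpha g(W^{e,0})
+\frac12\sum_{\alpha,\alpha'}\E[\eta w_\alpha w_{\alpha'}]\,
\E\partial_\alpha\partial_{\alpha'}g(W^{e,0})+O(n^{\eps-2}\omega|Y|).
\]
Since $w$ is centered,
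$\E\partial_\alpha g(W^{e,0})=\E\partial_\alpha g(W)+O(n^{\eps-1}\omega)$. By
(W2), the first sum is thus the $\nu$th term of the stated formula, up to
$O(n^{\eps-2}\omega|Y|)$.

In the second sum, $\E[\eta w_\alpha w_{\alpha'}]=O(n^{-3/2}|Y|)$. This is enough
for the $n$ diagonal positions. If $e=\{i,j\}$ with $i\neq j$, then $g$ and
$\partial_\alpha\partial_{\alpha'}g$ are $i$-odd. Replacing $W^{e,0}$ by $W$ in
$\E\partial_\alpha\partial_{\alpha'}g$ costs $O(n^{\eps-1/2}\omega)$. By
\eqref{odd}, the second sum is then $O(n^{\eps-2}\omega|Y|)$. Summing over $\nu$
completes the proof.
\end{proof}

The sums over $\nu$ will be evaluated with
\begin{equation}\label{compl}
\frac2\beta\sum_\nu X_\nu MX_\nu=(\Tr M)I+\Big(\frac2\beta-1\Big)M^{\mathsf T},
\qquad
\frac2\beta\sum_\nu\Tr(X_\nu M)X_\nu=M+\Big(\frac2\beta-1\Big)M^{\mathsf T}.
\end{equation}
When $\beta=1$, resolvents are symmetric and transposition reverses a word.

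\section{Weak convergence of the local spectra at distant times}

We keep the notation of Section 3, and put
\[
S^{(n)}_a(\zeta)=\Tr R_a(\zeta)+\frac E{2\psi},\qquad Q_a=(1+A_a^2)^{-1}.
\]
Our aim is the joint limit of the spectra and of the functions $S_a^{(n)}$ when
the matrices are far from each other. We first derive a loop equation and two
estimates.

Write $R=R_1(\zeta)$, $U=U_1(\zeta)$, $z=E+\zeta/L$ and $w=\psi^{-1}(2m(z)+z)$.
Let $\Phi=\varphi(U_{a_1}(\zeta_1),\dots,U_{a_l}(\zeta_l))$ be as in Lemma
\ref{size}. We count $\overline{U_a(\zeta)}=U_a(\bar\zeta)$ among the variables
and use Wirtinger derivatives. Apply Lemma \ref{ibp} with $Y=W_1$ and
$F=LR\,\Phi/n$, which has size $1/n$. With $m_n=\psi\Tr R$, we have
$\Tr(W_1LR)/n=1+zm_n$. Also $1+zm_n+m_n^2=\psi^2U(U+w)$, because
$1+zm(z)+m(z)^2=0$. Using \eqref{compl} and dividing by $\psi^2$, we obtain
\begin{equation}\label{loop}
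\E\Big[\Big(U(U+w)+\big(\tfrac2\beta-1\big)\Tr R^2\Big)\Phi\Big]
+\frac2\beta\sum_j\rho_{1a_j}\E\Big[\partial_j\varphi\,
\Tr\big(R\,R_{a_j}(\zeta_j)^2\big)\Big]=O(n^\eps/\Lambda).
\end{equation}
Note that $\Lambda\ge cn^{1/3}$. As in \cite{BMP}, the loop equation removes the
factor $n^\eps$ from \eqref{Urough}.

\begin{lemma}\label{local}
For every $q\geq1$, we have $\|U_a(\ii y)\|_{L^q}\le C_q\,y^{-3/4}$ for
$1\le y\le L$. Consequently $\Tr Q_a$ and $S_a^{(n)}(\zeta)$ are bounded in every
$L^q$, locally uniformly in $\zeta\in\C\setminus\R$.
\end{lemma}

\begin{proof}
Take $a=1$ and $\zeta=\ii y$. By \eqref{m}, $\im(U+w)\ge\im\Tr R+c$ for every
matrix. So $\Phi=U^{p-1}\bar U^p/(U+w)$ is allowed in \eqref{loop}, for any
integer $p\ge1$. Since $\|R\|_2^2=\im\Tr R/y$, we have $|\Tr R^2|\le|U+w|/y$ and
$|\Tr(R\,R_1(\pm\ii y)^2)|\le|U+w|/y^2$. Hence
\[
\E|U|^{2p}\le Cy^{-1}\E|U|^{2p-1}+Cy^{-2}\E|U|^{2p-2}+Cn^{-1/4}.
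\]
Young's inequality gives $\E|U|^{2p}\le Cy^{-2p}+Cn^{-1/4}$, which is enough if
$y^{2p}\le n^{1/4}$. For larger $y$, use \eqref{Urough} with $\eps<1/(32p)$. The
last claim follows from \eqref{m}, from $\Tr Q_a=\im S_a^{(n)}(\ii)$, and from
$|S_a^{(n)}(\zeta)-S_a^{(n)}(\ii)|\le C\Tr Q_a$.
\end{proof}

The next lemma says that the local eigenvectors of distant matrices are nearly
orthogonal. In Section 5 we will need its exponent to exceed $1/2$.

\begin{lemma}\label{overlap}
If $r=\Lambda(1-\rho_{12}^2)\ge1$, then $\E\Tr(Q_1Q_2)\le Cr^{-11/20}$.
\end{lemma}

\begin{proof}
By Lemma \ref{local} we may assume that $r$ is large. Put $\rho=\rho_{12}$,
$y=r^{2/5}\le L$, $R=R_2(\ii y)$ and $J=\Tr(Q_1R)$. Apply Lemma \ref{ibp} with
$Y=W_2-\rho W_1$ and $F=LRQ_1$, which has size $\psi$. Here
$\langle Y,W_1\rangle=0$ and $\langle Y,W_2\rangle=|Y|^2=r/\Lambda$. The error is
$n^\eps\sqrt{r/n}\le r^\eps$, because $r\le n$. By \eqref{compl},
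\[
\E\Tr(YF)=-r\,\E\big[J\Tr R+\big(\tfrac2\beta-1\big)\Tr(Q_1R^2)\big]+O(r^\eps).
\]
On the other hand $LY=A_2-\rho A_1+LE(1-\rho)$, so
\[
\Tr(YF)=\big(\ii y+LE(1-\rho)\big)J+\Tr Q_1-\rho\Tr(Q_1A_1R).
\]
The last two terms are bounded in $L^1$, since
$|\Tr(Q_1A_1R)|^2\le\Tr Q_1\Tr Q_2$. Therefore
\[
\alpha\,\E J=-\E[U_2(\ii y)J]-\big(\tfrac2\beta-1\big)\E\Tr(Q_1R^2)+O(r^{\eps-1}),
\]
where $\alpha=\psi^{-1}m(E+\ii y/L)+(\ii y+LE(1-\rho))/r$ is deterministic and
$\im\alpha\ge c$.

Since $\im J=y\Tr(Q_1RR^*)$, the Cauchy--Schwarz inequality gives
\[
|\Tr(Q_1R^2)|\le\im J/y,\qquad |J|^2\le\Tr Q_1\cdot\im J/y .
\]
Let $x=\E\im J\le|\E J|$. With Lemma \ref{local} we find
\[
c\,x\le Cy^{-5/4}x^{1/2}+x/y+Cr^{\eps-1}.
\]
As $y$ is large, $x\le C(y^{-5/2}+r^{\eps-1})\le Cr^{\eps-1}$. Finally
$Q_2\le y^2RR^*$, so $\E\Tr(Q_1Q_2)\le yx\le Cr^{\eps-3/5}$.
\end{proof}

For $\zeta,\zeta'$ in a compact subset of $\C\setminus\R$, we will use the lemma
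through the inequality
\begin{equation}\label{HS}
\|R_a(\zeta)R_b(\zeta')\|_2^2\le C\Tr(Q_aQ_b).
\end{equation}

We need two known results. List the eigenvalues $\xi^{(n)}_{a,j}$ of $A_a$ by the
same rule as $\xi$. The first result is universality for a single Wigner matrix:
the sequence $\xi_a^{(n)}$ converges in law to $\xi$, in the product topology.
See \cite{BEYY} for the bulk, and \cite[Theorem 2.4]{EYY}, with the extension to
several eigenvalues stated there, for the edge.

The second is the following case of the criterion of Bourgade and Huang
\cite[Section 1.1]{BH}. Let $s_n(\zeta)=\sum_j(x_j^{(n)}-\zeta)^{-1}+c_n$, with
finitely many random real points $x_j^{(n)}$ and real $c_n$, be bounded in every
$L^q$. Suppose that for each $p\ge1$, locally uniformly in non-real
$\zeta_1,\dots,\zeta_p$,
\begin{multline}\label{BH}
\E\Big[\Big(s_n(\zeta_1)^2-\fs(\zeta_1)^2+\big(\tfrac2\beta-1\big)s_n'(\zeta_1)\Big)
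\prod_{j=2}^ps_n(\zeta_j)\Big]\\
+\frac2\beta\sum_{j=2}^p\E\Big[\Big(\partial_{\zeta_j}
\frac{s_n(\zeta_1)-s_n(\zeta_j)}{\zeta_1-\zeta_j}\Big)
\prod_{l\ne1,j}s_n(\zeta_l)\Big]\longrightarrow0 .
\end{multline}
Then the point process $\sum_j\delta_{x_j^{(n)}}$ converges in law, for the vague
topology, to $\sum_j\delta_{\xi_j}$.

\begin{proposition}\label{indep}
Suppose that $\Lambda(1-\rho_{ab}^2)\to\infty$ for all $a\ne b$. Let $y$ range
over the rationals in $[1,\infty)$. Then the $k$ pairs
$\big(\xi^{(n)}_a,(S^{(n)}_a(\ii y))_y\big)$ converge jointly in law to
independent copies of $\big(\xi,(S(\ii y))_y\big)$.
\end{proposition}

\begin{proof}
First fix $a$ and omit it. By Lemma \ref{local} and \eqref{m},
\begin{equation}\label{Sy}
\limsup_{n\to\infty}\E|S^{(n)}(\ii y)-\fs(\ii y)|\le Cy^{-3/4}.
\end{equation}
The sum of $|\xi^{(n)}_j|^{-2}$ over $|\xi_j^{(n)}|>y$ is at most
$2\im S^{(n)}(\ii y)/y$, so its mean is asymptotically $O(y^{-1/2})$. For fixed
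$y,y'$ we have $(x-\ii y)^{-1}-(x-\ii y')^{-1}=O((1+x^2)^{-1})$. It follows that
the differences $S^{(n)}(\ii y)-S^{(n)}(\ii y')$ converge, jointly with
$\xi^{(n)}$, to $S(\ii y)-S(\ii y')$. Let $y'\to\infty$. By \eqref{Sy} and Lemma
\ref{xi}, both $S^{(n)}(\ii y')$ and $S(\ii y')$ may be replaced by
$\fs(\ii y')$. This proves the convergence of each pair.

For the independence, let $\Psi$ be a smooth function of finitely many
$S_a^{(n)}(\ii y)$ with $a\ge2$, with bounded derivatives and values in $[1,2]$.
Use \eqref{loop} with $\zeta=\zeta_1$ and
$\Phi=\Psi\prod_{j=2}^pS_1^{(n)}(\zeta_j)$. Each term containing a derivative of
$\Psi$ has a factor
\[
|\Tr(R_1R_a^2)|\le\|R_1R_a\|_2\|R_a\|_2,\qquad a\ge2.
\]
These terms tend to zero by \eqref{HS} and Lemmas \ref{local} and \ref{overlap}.
By \eqref{m},
\[
U(U+w)=S_1^{(n)}(\zeta_1)^2-\fs(\zeta_1)^2+o(1)\big(1+|S_1^{(n)}(\zeta_1)|\big).
\]
Moreover $\Tr R_1(\zeta_1)^2$ and $\Tr(R_1(\zeta_1)R_1(\zeta_j)^2)$ are the two
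derivatives that appear in \eqref{BH}. So $S_1^{(n)}$ satisfies \eqref{BH} under
the probability $\Psi\,d\PP/\E\Psi$. Hence the spectrum of $A_1$ has the same
limit in law under this probability as under $\PP$.

Let $(\xi_a,S_a)_{a\le k}$ be any subsequential joint limit. We have shown that
$\xi_1$ is independent of the family $(S_a(\ii y))_{a\ge2,\,y}$. This family
determines the meromorphic functions $S_a$, and thus their poles $\xi_a$, for
$a\geq2$. Also $S_1$ is a function of $\xi_1$. So the first pair is independent
of the others taken together, and the same holds for every index.
\end{proof}

\section{Convergence to the operator-valued process}

The idea of the proof is to keep the matrix at each base point and to make the
increments around it Gaussian and independent of it. In the eigenbasis of the
base matrix, the process is then a diagonal matrix plus a Gaussian one, and
Section 2 applies.

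\begin{proof}[Proof of Theorem \ref{main}]
Part (i) follows from Proposition \ref{op} and Lemma \ref{xi}, by conditioning on
$\xi$. For part (ii) we may assume that $T$ is finite and contains the base point
$o(t)$ of the class of each $t$.

\smallskip
\emph{Step 1: Gaussian increments.} Put $c_t=\rho_n(t,o(t))$ and
$Y(t)=W(t)-c_tW(o(t))$. Then
\[
\langle Y(t),W(o(t))\rangle=0,\qquad |Y(t)|^2=1-c_t^2=O(1/\Lambda).
\]
Let $\tilde Y$ be a centered Gaussian process independent of $W$. Within each
class it has the covariance of $Y$, and its parts in different classes are
independent. For $\vartheta\in[0,\pi/2]$ define
\[
W_\vartheta(t)=c_tW(o(t))+\cos\vartheta\,Y(t)+\sin\vartheta\,\tilde Y(t).
\]
This is a Wigner process, uniformly in $\vartheta$, and $W_0=W$. Denote its
correlation by $\rho_\vartheta$, and derivatives in $\vartheta$ by a dot. We have
$|\dot W_\vartheta(t)|\le C\Lambda^{-1/2}$, and $\dot\rho_\vartheta(s,t)=0$
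whenever $s$ and $t$ are equivalent.

Let $\Phi=\varphi(\Tr\Pi_1,\dots,\Tr\Pi_l)$, where $\varphi$ is smooth and
bounded with bounded derivatives. Each $\Pi_j$ is a word of length at least two,
with spectral parameters $\pm\ii$, that involves only one class. Apply Lemma
\ref{ibp} with $\dot W_\vartheta(t)$ in the role of $Y$ and with
$F=\sum_\nu X_\nu\partial_{t,\nu}\Phi$, which has size $\psi$. Sum over $t$ and
symmetrize. Since $\psi\Lambda^{-1/2}=n^{-1/2}$, we get
\begin{equation}\label{interp}
\frac d{d\vartheta}\E\Phi(W_\vartheta)=\frac1{\beta n}\sum_{s,t}
\dot\rho_\vartheta(s,t)\sum_\nu\E\,\partial_{s,\nu}\partial_{t,\nu}\Phi(W_\vartheta)
+O(n^{\eps-1/2}).
\end{equation}

Only inequivalent $s,t$ contribute. Fix such a pair and let
$D_n=d_n(o(s),o(t))\to\infty$. Then
\[
|\langle W(o(s)),Y(t)\rangle|=|\langle W(o(s))-W(o(t)),Y(t)\rangle|
\le C\sqrt{D_n}/\Lambda .
\]
The same holds with $s$ and $t$ exchanged, and
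$|\langle Y(s),Y(t)\rangle|\le C/\Lambda$. Hence
$|\dot\rho_\vartheta(s,t)|\le C\sqrt{D_n}/\Lambda$. Next,
$|W_\vartheta(t)-W(o(t))|\le C\Lambda^{-1/2}$. The triangle inequality and the
second condition in \eqref{hyp} therefore give
$\Lambda(1-\rho_\vartheta(s,t)^2)\ge cD_n$ for large $n$.

No $\Pi_j$ depends on both $s$ and $t$. By \eqref{dtr} and \eqref{compl},
$\sum_\nu\partial_{s,\nu}\partial_{t,\nu}\Phi$ is thus a bounded linear
combination of terms $L^2\Tr(\Pi'\Pi'')$. Here $\Pi'$ and $\Pi''$ have length at
least two, $\Pi'$ begins and ends with a resolvent at time $s$, and $\Pi''$
begins and ends with one at time $t$. Using \eqref{HS} at both junctions, we get
$|\Tr(\Pi'\Pi'')|\le C\Tr(Q_sQ_t)$. By Lemma \ref{overlap}, the pair contributes
to \eqref{interp} at most
\[
C\,\frac{L^2}{n}\cdot\frac{\sqrt{D_n}}\Lambda\cdot D_n^{-11/20}
=CD_n^{-1/20}\longrightarrow0 .
\]
We conclude that $\E\Phi(W)-\E\Phi(W_{\pi/2})\to0$.

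\smallskip
\emph{Step 2: the limit for $W_{\pi/2}$.} For each base point $o$, choose
measurably an orthogonal or unitary matrix $O_o$ with
$O_o^*A_n(o)O_o=\diag(\xi^{(n)})$. We omit the class from the notation. For $t$
in the class of $o$,
\[
\tilde A_n(t):=O_o^*\,L(W_{\pi/2}(t)-E)\,O_o
=c_t\Big(\diag(\xi^{(n)})+G^{(n)}(t)-LE\,\frac{1-c_t}{c_t}\Big),
\]
where $G^{(n)}(t)=Lc_t^{-1}O_o^*\tilde Y(t)O_o$. By the conjugation invariance of
$\tilde Y$, the process $G^{(n)}$ is Gaussian and independent of $W$, and its
parts in different classes are independent. It satisfies \eqref{G} with the kernel
$\Lambda(\rho_n(s,t)-c_sc_t)/(c_sc_t)$, which tends to $\Gamma(s,t)$. In
particular its variance is $v_n=\Lambda(1-c_t^2)/c_t^2\to v=v(t)$. We have
\[
-LE\,\frac{1-c_t}{c_t}=-\frac{v_nE}{2\psi}+\frac{v_nE\,(1-c_t)}{2\psi(1+c_t)} .
\]
Since $1-c_t=d_n(o,t)/(2\Lambda)$, the last term tends to $0$ in the bulk. At the
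edge, where $\psi\Lambda=1$, it tends to $v^2/4$.

Fix a rational $y\ge1$. Let $M^{(n)}_K$ and $M_K$ be the matrices of Section 2
built from $(\xi^{(n)},G^{(n)}(t))$ and from $(\xi,G(t))$, and let
$M_\infty=\lim_KM_K$. By the definitions of $S^{(n)}$ and $S$,
\begin{equation}\label{two}
c_t^{-1}\tilde A_n(t)=M^{(n)}_n-v_n\re S^{(n)}(\ii y)+\chi v^2+o(1),\qquad
A(t)=M_\infty-v\re S(\ii y)+\chi v^2 .
\end{equation}

Proposition \ref{indep} applies to the base points. By Skorohod's representation
theorem, we may assume that the convergence there is almost sure. Independently
of this, we couple the Gaussian processes so that $G^{(n)}\to G$ entrywise. Now
condition on the spectra. We have
$\theta_0^{(n)}=\im S^{(n)}(\ii y)/y\to\theta_0$, and hence
$\theta_K^{(n)}\to\theta_K$ for each $K$. Also $M_K^{(n)}\to M_K$ for each $K$.
Apply Lemma \ref{mart} to both sequences, and let first $n\to\infty$ and then
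$K\to\infty$. For every $\delta>0$ this gives
\[
\limsup_{n\to\infty}\PP\Big(\big\|R_{M_n^{(n)}}(\ii y)-R_{M_\infty}(\ii y)\big\|_2
>\delta\Big)\le C\big(\theta_0^{1/2}+\theta_0\big),
\]
with $C$ independent of $y$ and $\delta$. By \eqref{two} and \eqref{shift}, the
same bound holds for $\|R_{\tilde A_n(t)}(\ii)-R_{A(t)}(\ii)\|_2$. This quantity
does not depend on $y$. Letting $y\to\infty$, we see that it tends to zero in
probability, for every $t$.

\smallskip
\emph{Step 3: test functions.} Traces of words of length at least two are
continuous in the resolvents for the Hilbert--Schmidt norm. By Steps 1 and 2,
those traces for $A_n$ that involve a single class converge jointly in law to the
corresponding traces for $A$. Given $f_1,\dots,f_p\in C_c(\R)$, approximate
$(1+x^2)f_1,f_2,\dots,f_p$ within $\delta$, uniformly on $\R$, by polynomials in
$(x\pm\ii)^{-1}$. This changes the trace in (ii) by at most
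$C\delta\Tr Q_{t_1}$. By Lemma \ref{local} this error is uniformly small in
probability, and the same is true of the error for the limit operators. This
proves (ii) for products within a class.

Otherwise, two consecutive times $s=t_j$ and $t=t_{j+1}$ are inequivalent, and
\[
\|f_j(A_n(s))f_{j+1}(A_n(t))\|_1\le C\,(\Tr Q_s)^{1/2}\big(\Tr(Q_sQ_t)\big)^{1/2}.
\]
This tends to zero in probability by Lemmas \ref{local} and \ref{overlap}.
\end{proof}

\section{Convergence to the fractional sine process and the fractional Airy line ensemble}

For the matrix fractional Brownian motion, Theorem \ref{main} identifies the
finite-dimensional limits. Tightness will come from the Gaussian rotation
argument of Maurey and Pisier \cite{Pi}, and the local behavior from Lemma
\ref{mart}.

\begin{proof}[Proof of Theorem \ref{fbm}]
The process $W(u)=t_u^{-H}B^{(n)}(t_u)$ is a stationary Gaussian Wigner process
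with $\rho_n\ge0$. With $h=|u-u'|\Lambda^{-1/(2H)}$,
\[
d_n(u,u')=\Lambda\Big[\big(2\sinh(h/2)\big)^{2H}-\big(2\sinh(Hh/2)\big)^2\Big].
\]
Since $H<1$, this tends to $|u-u'|^{2H}$. On compact sets it is at most
$C|u-u'|^{2H}$. Theorem \ref{main}, with a single class and $o=0$, gives the
convergence of the finite-dimensional distributions of $\Xi^{(n)}$. At the edge,
$\mathcal A_1^{(n)}(u)$ is tight for each $u$, so the ordered atoms converge too.

\smallskip
\emph{Tightness.} Write $\rho_n(u,u')=\cos\vartheta_0$ with
$\vartheta_0\in[0,\pi/2]$, so that $\vartheta_0^2\le Cd_n(u,u')/\Lambda$. Let
$Z,Z'$ be independent copies of $W(0)$ and put
$Z_\vartheta=Z\cos\vartheta+Z'\sin\vartheta$. The pair $(W(u),W(u'))$ has the law
of $(Z_0,Z_{\vartheta_0})$, and $\dot Z_\vartheta$ is an independent copy of
$Z_\vartheta$. For Lipschitz $F$, we integrate the derivative of $F(Z_\vartheta)$
and condition on $Z_\vartheta$. This gives
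\[
\|F(W(u))-F(W(u'))\|_{L^q}\le C_q\,\vartheta_0\,n^{-1/2}\,
\big\|\,\|\nabla F(Z)\|_2\big\|_{L^q}.
\]
If $F$ is $L$ times the $j$th eigenvalue, then $\|\nabla F\|_2\le L$. If
$F=\Tr f(A_n)$ with $f\in C_c^1(\R)$, then
$\|\nabla F\|_2^2\le CL^2\Tr(1+A_n^2)^{-1}$, and Lemma \ref{local} applies. In
both cases the right side is at most $C\sqrt{d_n(u,u')}\le C|u-u'|^H$ on compact
sets, for every $q$. By Kolmogorov's criterion, the processes
$\int f\,d\Xi^{(n)}_u$ are tight, and hence $\Xi^{(n)}$ is tight in
$C(\R,\mathcal M(\R))$. At the edge the curves $\mathcal A^{(n)}_j$ are tight as
well. This proves the weak convergence, and the limit inherits stationarity.

\smallskip
\emph{Mixing.} Fix a finite set $I\subset\R$ and a sequence $T_k\to\infty$. Choose
increasing $n_k$ such that $d_{n_k}(0,T_k)\ge T_k^{2H}/2$ and such that the laws
of $\Xi^{(n_k)}$ and $\Xi^H$ at the times $I\cup(T_k+I)$ are within Prokhorov
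distance $1/k$. Along this subsequence, $I$ and $T_k+I$ are two different classes.
By Theorem \ref{main}, the restrictions of $\Xi^H$ to them are asymptotically
independent.

\smallskip
\emph{Local behavior.} Condition on $\xi$, whose points are distinct. Fix $j$,
$u\ne0$ and $\delta>0$. We use Section 2 with $G=G(\eps u)$ and
$v=|\eps u|^{2H}\le1$. Choose $y$ such that $\PP(\Omega^c)\le\delta$, and let
$M'=M_K\oplus\diag(\xi_l)_{l>K}$. By \eqref{m2} there is $K\ge j$, independent of
$\eps$, such that with probability at least $1-2\delta$,
\[
\|R_{M_\infty}(\ii y)-R_{M'}(\ii y)\|_2\le\delta|b_j|^2\sqrt v .
\]
Both resolvents are normal, so the same quantity bounds the Hausdorff distance
between their spectra.

By finite-dimensional perturbation theory, $M'$ has an eigenvalue
$\xi_j+G_{jj}+O(v)$, where the error is in probability. With probability tending
to one, the rest of its spectrum stays away from $\xi_j$. The derivative of
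$x\mapsto(x-\ii y)^{-1}$ at $\xi_j$ has modulus $|b_j|^2$. So for small $\eps$,
the spectrum of $M_\infty$ near $\xi_j$ is nonempty and lies within
$2\delta\sqrt v$ of that eigenvalue. By \eqref{two}, $A(\eps u)$ differs from
$M_\infty$ by a scalar of order $v$. As $\delta$ was arbitrary,
\[
\eps^{-H}\big(\xi_j(\eps u)-\xi_j-G_{jj}(\eps u)\big)\longrightarrow0
\quad\text{in probability.}
\]
The processes $\eps^{-H}G_{jj}(\eps u)$ are independent fractional Brownian
motions of variance $\frac2\beta|u|^{2H}$, which proves the stated limit.

Finally, suppose that $\Xi^H$ is Markov. Then $\xi_1(\eps)$ and $\xi_1(-\eps)$ are
conditionally independent given $\Xi_0^H$, and so are their rescaled limits. These
limits have correlation $1-2^{2H-1}$, which vanishes only for $H=1/2$.
\end{proof}

\end{document}
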